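\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Geodesic webs and the general solution of Darboux's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve by quadratures Darboux's problem of describing the surfaces whose geodesic flow has a first integral polynomial in momenta. For every degree $n$, near every point of an open dense set, the smooth solutions correspond bijectively to a trigonometric polynomial together with at most $n$ functions of one variable. Both directions of the correspondence are explicit. We prove Abel's theorem and its converse for geodesic webs, and obtain from the same formula the geodesic webs with an Abelian relation, in particular the hexagonal 3-webs. Finally, we show that every $n\ge3$ is the least degree of a non-trivial polynomial integral for some real-analytic convex billiard table arbitrarily close to the Euclidean disc.
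\end{abstract}

\section{Introduction}

Lay a thin straight lath on a curved shell and let it take its own course: it follows a geodesic. Three families of laths can be woven into an arbitrarily fine net of triangles only if the three foliations form a hexagonal web, and most shells carry no such web. In 1899 Finsterwalder \cite{Fi} found these nets on surfaces of revolution and asked for other surfaces having them. St\"ackel wrote down the equations, and Sauer and Volk found particular solutions (see \cite{Ag} for this history).

Agafonov \cite{Ag} proved that hexagonal geodesic 3-webs are exactly the webs of zero directions of cubic integrals of the geodesic flow. Thus Finsterwalder's question is the case $n=3$ of a problem going back to Darboux \cite{Da}: {\it describe all metrics on a surface whose geodesic flow has an integral polynomial of degree $n$ in momenta.} For $n=1$ the answer is the metrics of revolution. For $n=2$ it is the Liouville metrics $(X(x)+Y(y))(dx^2+dy^2)$. To our knowledge, no such answer has been available for any $n\ge 3$ (compare \cite{MP}).

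Local solutions exist in every degree \cite{Te}. Bialy and Mironov \cite{BM11} showed that the governing system is semi-Hamiltonian, its Riemann invariants being the critical values of the integral on the unit circle. Tsarev's generalized hodograph method \cite{Ts} then reduces the problem to an overdetermined linear system, which still has to be solved. Pavlov and Tsarev \cite{PT} constructed infinite series of its solutions, obtained multiparametric families of metrics, and raised the question of completeness. Other coordinates and integrals with multiple roots were treated in \cite{MP}, and explicit examples of low degree were given in \cite{Ap}.

In this paper we give the general solution. In suitable isothermal coordinates the metric is $\Lambda^2(dx^2+dy^2)$, and on unit vectors the integral is a trigonometric polynomial $F(\theta)=2\Lambda^n\cos n\theta+\dots$. Let $\theta_1,\dots,\theta_N$ be those critical points of $F$ whose critical values are not constant on the surface, and let $c_j$ be these values at a base point. We prove (Theorem \ref{main}) that the coefficients of $F$, and with them the metric, are determined by the equations
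$$
\sum_{j=1}^N\int_{\gamma_j}h_j(F(\psi))\sqrt{\pm(F(\psi)-c_j)}\;\frac{F'(\psi)\,d\psi}{\sin(\theta_i-\psi)}=\Lambda\,(x\sin\theta_i-y\cos\theta_i),\qquad i=1,\dots,N.
$$
Here $\gamma_j$ is the short arc through $\theta_j$ joining two roots of $F=c_j$, and the $h_j$ are arbitrary functions of one variable. Every $C^\infty$ solution has this form near every point of an open dense set, whether its critical points are real, complex or multiple. The functions $h_j$ are unique, and are recovered from the metric by a quadrature. So the formula classifies these germs up to isometry.

The theorem also covers a class of rational integrals, and this class has a meaning in web geometry. We show (Theorem \ref{abel}) that the Abelian relations of a geodesic $d$-web correspond to integrals of the form $Q_{d-3}/P_d$, where the subscripts are degrees in momenta and $P_d$ vanishes on the web. In the plane this is Abel's theorem and its converse \cite{PP}. For $d=3$ it is the theorem of \cite{Ag}. In particular, the web of a polynomial integral of odd degree $d\geq 3$ always has an Abelian relation, contrary to what the concluding remarks of \cite{Ag} suggest.

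Finally, we treat a global problem. By the work of Bolotin \cite{Bo}, Bialy and Mironov \cite{BM17} and Glutsyuk \cite{Gl}, a smooth convex billiard of constant curvature with a non-trivial polynomial integral has one of degree at most two. We prove (Theorem \ref{bill}) that in variable curvature every degree occurs as the least one, even for analytic deformations of the Euclidean disc.

Several of our tools are known. L\"owner equations for systems of hydrodynamic type are due to Gibbons and Tsarev \cite{GT}, and appear for the present problem in \cite{PT}. Producing solutions from Cauchy integrals on a family of branched covers is the method of Krichever \cite{Kr} and of Kokotov and Korotkin \cite{KK}. Inversion formulas for reductions of the Benney equations were studied in \cite{YG}. The construction of metrics from holomorphic discs in Section \ref{billsec} follows LeBrun and Mason \cite{LM}.

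\section{First integrals as functions of the angle}

Let $(M,g)$ be a smooth Riemannian surface with a local orthonormal coframe $\omega_1,\omega_2$, and let $\theta$ be the corresponding angle on unit circles. Put
$$\alpha(\theta)=\cos\theta\,\omega_1+\sin\theta\,\omega_2,\qquad w=e^{i\theta}.$$
A prime denotes $\partial_\theta$, and $d_M$ is the differential at fixed $\theta$. The geodesic flow spans the kernel of $d\alpha$ on the unit tangent bundle. So $F$ is a first integral if and only if $dF\wedge d\alpha=0$, that is,
\begin{equation}\label{int}
F'\,d_M\alpha=d_MF\wedge\alpha'.
\end{equation}
If $F$ is rational in $w$, this identity holds also for complex $\theta$. It says that $\alpha(\theta(p))$ is a closed form on $M$ whenever $\theta(p)$ is a simple root of $F(p,\theta)={\rm const}$.

\begin{definition}
A symbol of order $n\in\mathbb Z\setminus\{0\}$ is a rational function $F$ of $w$, real for real $\theta$, such that $F(\theta+\pi)=(-1)^nF(\theta)$ and $F=aw^n(1+O(w^{-2}))$, $a\neq0$, as $w\to\infty$. It is normalized if $a=\Lambda^n$ for a given $\Lambda>0$.
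\end{definition}
A homogeneous polynomial of degree $n\geq1$ in momenta, not divisible by the Hamiltonian, restricts to a symbol of order $n$. Critical points and poles of symbols are counted in $\mathbb C/\pi\mathbb Z$. A polynomial symbol has $n$ critical points, counted with multiplicity.

Let $F$ be an integral which is a ratio of trigonometric polynomials with smooth coefficients, and which is a symbol on almost all fibres. We call a point of $M$ {\it regular} if
\begin{itemize}
\item near it $F$ is a symbol of constant order, whose poles and critical points $\theta_j$ vary smoothly and keep their multiplicities;
\item each critical value $r_j=F(\theta_j)$ is either constant near the point or has $dr_j\ne0$ at it.
\end{itemize}
Regular points form an open dense set. We call $\theta_j$ {\it active} if $dr_j\neq0$. All other critical points, and all poles, are called {\it frozen}.

The first claim below is the usual normalization of Birkhoff and Kolokoltsov \cite{Ko}. The second contains the Riemann invariants of \cite{BM11}.

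\begin{lemma}\label{basic}
Near a regular point there are coordinates $z=x+iy$, centred at this point, in which $g=\Lambda^2(dx^2+dy^2)$ and $F$ is normalized with the same $\Lambda$. They are unique up to a finite group of rotations and reflections. An active critical point is simple and satisfies
\begin{equation}\label{char}
dr_j\wedge\alpha'(\theta_j)=0.
\end{equation}
If it is not real, then $r_j$ is a complex-valued local coordinate on $M$.
\end{lemma}
\pf In isothermal coordinates $\alpha=\frac\Lambda2(w\,d\bar z+w^{-1}dz)$. The leading term of (\ref{int}) at $w=\infty$ gives $d(a/\Lambda^n)\wedge d\bar z=0$. So $a/\Lambda^n$ is antiholomorphic, and we replace $d\bar z$ by $(a/\Lambda^n)^{-1/n}d\bar z$. Only the choices of the root and of the orientation remain free.

Equation (\ref{int}) at $\theta_j$ is (\ref{char}). If $\theta_j$ is multiple, the $\theta$-derivative of (\ref{int}) at $\theta_j$ gives also $dr_j\wedge\alpha(\theta_j)=0$. Since $\alpha\wedge\alpha'=\omega_1\wedge\omega_2$, this forces $dr_j=0$. For non-real $\theta_j$, the real and imaginary parts of $\alpha'(\theta_j)$ are independent, which proves the last claim. \qed

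\section{Abel's theorem for geodesic webs}

Consider a $d$-web with directions $\phi_1,\dots,\phi_d$, distinct modulo $\pi$. The 1-forms annihilating its $j$-th foliation are $\sigma_j=\rho_j\,\alpha'(\phi_j)$, where $\rho_j$ is a function. They form an {\it Abelian relation} if they are closed and $\sum\sigma_j=0$. We assume that no $\rho_j$ vanishes; otherwise one passes to a subweb on a smaller open set. A 3-web is hexagonal exactly when it has such a relation.

\begin{theorem}\label{abel}
The web is geodesic and the forms $\sigma_j$ are an Abelian relation if and only if
$$
R(\theta)=\sum_{j=1}^d\frac{\rho_j}{\sin(\theta-\phi_j)}
$$
is a first integral of the geodesic flow and $R=O(w^{-3})$ as $w\to\infty$.
\end{theorem}
\pf The coefficient of $w^{-1}$ in $R$ is $2i\sum\rho_je^{i\phi_j}$. It vanishes if and only if $\sum\sigma_j=0$. Assume this. Then
$$\mathcal E=R'\,d_M\alpha-d_MR\wedge\alpha'$$
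is meromorphic and $\pi$-periodic in $\theta$, and tends to zero as $\im\theta\to\pm\infty$. So $\mathcal E=0$ if and only if it has no poles.

Put $u=\theta-\phi_j$. Near $u=0$ we have $R'=-\rho_ju^{-2}+O(1)$ and $d_MR=\rho_j\,d\phi_j\,u^{-2}+d\rho_j\,u^{-1}+O(1)$. Using $\alpha''=-\alpha$, we get
$$
\mathcal E=-\frac{\rho_j\,d\big(\alpha(\phi_j)\big)}{u^2}-\frac{d\sigma_j}{u}+O(1).
$$
The form $\alpha(\phi_j)$ is dual to the unit tangent field of the $j$-th foliation. It is closed if and only if the leaves are geodesics. \qed

\begin{corollary}\label{webs}
Geodesic $d$-webs with an Abelian relation correspond to the integrals $F=1/R$ that are symbols of odd order $n\ge3$ with exactly $d$ zeros, all real and simple. In particular, the web of a polynomial integral of odd degree $d\geq3$ with $d$ distinct real roots has an Abelian relation.
\end{corollary}
Indeed, for such a symbol $1/F$ has a partial fraction expansion of the above form. Reducing $R$ to a common denominator gives $Q_{d-3}/P_d$. For $d=3$ the numerator does not depend on $\theta$, and we recover the cubic integral of \cite{Ag}.

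\medskip\noindent{\bf Remark.} The function $R$ is the fibrewise Hilbert transform of a measure concentrated on the web. So Theorem \ref{abel} may be viewed as a singular counterpart of the commutator formula of Pestov and Uhlmann \cite{PU}.

\section{The general solution}

\subsection{Moving the critical values}

Fix a normalized symbol $F^0$ and a conjugation-invariant set $\theta_1,\dots,\theta_N$ of its simple critical points. We represent conjugate points by conjugate complex numbers, and put $c_j=F^0(\theta_j)$.

We use Riemann's existence theorem in its standard local form. There is a unique family $F=F_r$ of rational functions of $w$ of the same parity, holomorphic in $r\in\mathbb C^N$ near $c$, with $F_c=F^0$ and the following properties:
\begin{itemize}
\item $F$ has simple critical points $\theta_j(r)$ with the values $r_j$;
\item the other critical points and the poles keep their multiplicities and values;
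\item $F\sim(\Lambda w)^n$ at $w=\infty$ and $F\sim(\Lambda/w)^n$ at $w=0$, with the same $\Lambda=\Lambda(r)$.
\end{itemize}
Every function near $F^0$ with these properties belongs to the family. We call $r$ {\it real} if its components are conjugate whenever the $\theta_j$ are. Then $F_r$ is a normalized symbol. Put
$$
\partial_k=\frac{\partial}{\partial r_k},\qquad\kappa_k=\frac1{F''(\theta_k)},\qquad D_k=\partial_k-\kappa_k\cot(\theta-\theta_k)\,\partial_\theta .
$$

\begin{lemma}\label{low}
One has $D_kF=0$, $\partial_k\Lambda=-\kappa_k\Lambda$, and $\partial_k\theta_i=-\kappa_k\cot(\theta_i-\theta_k)$ for $i\ne k$. The equation
\begin{equation}\label{L}
D_ku(\theta)=\kappa_k\,\frac{u(\theta_k)\cos(\theta-\theta_k)-u(\theta)}{\sin^2(\theta-\theta_k)}
\end{equation}
holds for $u=\Lambda\cos\theta$ and $u=\Lambda\sin\theta$. It also holds for $u=1/\sin(\theta-\psi)$, where $\psi(r)$ is a simple root of $F_r={\rm const}$.
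\end{lemma}
\pf The function $\partial_kF/F'$ is $\pi$-periodic. Its only pole is $\theta_k$, which is simple with residue $\kappa_k$. It tends to $-i\,\partial_k\log\Lambda$ at $w=\infty$ and to $i\,\partial_k\log\Lambda$ at $w=0$. Hence it equals $\kappa_k\cot(\theta-\theta_k)$, and $\partial_k\log\Lambda=-\kappa_k$. Differentiating $F'(\theta_i)=0$ gives $\partial_k\theta_i$. Now (\ref{L}) is a trigonometric identity, checked in the Appendix. \qed

\subsection{The formula}

Near $\theta_j$ choose a coordinate $t$, holomorphic in $(\theta,r)$, such that
$$F=r_j-e_jt^2.$$
For real $\theta_j$ choose $e_j=\pm1$ so that $t$ is real. Otherwise take $e_j=1$, with conjugate coordinates at conjugate points. These choices are made once for each $F^0$.

\begin{definition}
Spectral data consist of $F^0$, the points $\theta_1,\dots,\theta_N$, and germs of functions $h_j$ at $c_j$ with $h_j(c_j)\ne0$. For real $\theta_j$, the function $h_j$ is real and smooth. For non-real $\theta_j$ it is holomorphic, and conjugate points carry the functions $h_j(f)$ and $\overline{h_j(\bar f)}$.
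\end{definition}
Let $Q$ be holomorphic near $\theta_j$. Write $Q(\psi)d\psi=q(t)dt$ and $\delta=e_j(r_j-c_j)$, and put
\begin{equation}\label{J}
J_j(Q)=\int_{-\sqrt\delta}^{\sqrt\delta}h_j(F)\sqrt{\delta-t^2}\,q(t)\,dt
=\delta\int_{-1}^1h_j\big(r_j-(r_j-c_j)s^2\big)\,q(s\sqrt\delta)\sqrt{1-s^2}\,ds .
\end{equation}
The second expression is the definition. Only the even part of $q$ contributes, so it is smooth in $r$ for both signs of $\delta$. Finally, set
$$
J=\sum_jJ_j,\qquad W(\theta)=J\Big(\frac{F'(\psi)}{\sin(\theta-\psi)}\Big).
$$
This is defined for $\theta$ off the arcs of integration. It is also defined for $\theta=\theta_i$, because $F'(\theta_i)=0$.

\begin{theorem}\label{main}
{\rm(a)} For any spectral data, the equations
\begin{equation}\label{H}
W(\theta_i)=\Lambda\,(x\sin\theta_i-y\cos\theta_i),\qquad i=1,\dots,N,
\end{equation}
determine a unique smooth real germ $r(x,y)$ with $r(0)=c$. The function $F_{r(x,y)}$ is a first integral of the geodesic flow of $g=\Lambda^2(dx^2+dy^2)$. The origin is a regular point, and the active critical points are $\theta_1,\dots,\theta_N$.

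{\rm(b)} Conversely, consider a smooth metric with a polynomial integral or, more generally, with an integral given by symbols. Near a regular point, in the coordinates of Lemma \ref{basic}, it is obtained in this way from unique spectral data. The functions $h_j$ are given by (\ref{inv}) below.

{\rm(c)} The pair $(g,F)$ is real-analytic in these coordinates if and only if all $h_j$ are.
\end{theorem}
\pf {\it Step 1: $W$ satisfies (\ref{L}).} We claim this for $\theta$ outside small discs around the $\theta_j$, and for $\theta=\theta_i$ with $i\neq k$. In the latter case the left side means $\partial_k(W(\theta_i))$, in accordance with Lemma \ref{low}.

If $h_j$ is holomorphic, then
$$
J_j\Big(\frac{F'}{\sin(\theta-\psi)}\Big)=\frac i2\oint h_j(f)\sqrt{e_j(c_j-f)}\;\frac{df}{\sin(\theta-\psi(f,r))}.
$$
The contour is a fixed small circle about $c_j$, traversed twice, and $\psi(f,r)$ is the root of $F_r=f$ near $\theta_j$. So the claim follows from Lemma \ref{low}. For smooth $h_j$ it follows by $C^1$-approximation with polynomials in (\ref{J}).

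\smallskip
{\it Step 2: proof of (a).} Let $E_i(r,x,y)$ be the difference of the two sides of (\ref{H}). The system $E_i=0$ is invariant under conjugation and holds at $(c,0,0)$. The function $Q_i=F'(\psi)/\sin(\theta_i-\psi)$ vanishes at $\theta_j$ for $j\neq i$, and does not vanish at $\theta_i$. By (\ref{J}), the matrix $\partial_jE_i$ at $(c,0,0)$ is therefore diagonal, and its entries are non-zero multiples of $h_i(c_i)$. The implicit function theorem gives $r(x,y)$.

Both sides of (\ref{H}) are values at $\theta_i$ of solutions of (\ref{L}). So for $k\ne i$ the derivative $\partial_kE_i$ is a linear combination of $E_i$ and $E_k$, and it vanishes on the solution. Differentiating $E_i=0$ now yields
$$
(\partial_iE_i)\,dr_i=\Lambda(\sin\theta_i\,dx-\cos\theta_i\,dy)=-\alpha'(\theta_i).
$$
Hence $dr_i\ne0$ and (\ref{char}) holds. For $u=\alpha$, the right side of (\ref{L}) is $-\kappa_k\alpha'(\theta_k)/\sin(\theta-\theta_k)$. Therefore
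$$
F'd_M\alpha-d_MF\wedge\alpha'=F'\sum_kdr_k\wedge D_k\alpha=-F'\sum_k\frac{\kappa_k\,dr_k\wedge\alpha'(\theta_k)}{\sin(\theta-\theta_k)}=0 .
$$

\smallskip
{\it Step 3: a generating function.} Now let $(g,F)$ be given. Take for $F^0$ the symbol at the origin and for $\theta_j$ its active critical points. By Lemma \ref{basic}, the symbol at $p$ is $F_p=F_{r(p)}$. Fix small discs $\Delta_j$ around the $\theta_j$, and a point $p=(x,y)$ close to the origin.

For $\tilde p$ near the origin and $\psi$ outside the discs, let $\tilde\psi$ be the root of
$$F_{\tilde p}(\tilde\psi)=F_p(\psi)$$
close to $\psi$. It is holomorphic in $\psi$ even at the frozen points, because there the two functions have the same local normal form. At the ends of the cylinder, the normalization gives
$$\Lambda(\tilde p)e^{\pm i\tilde\psi}=\Lambda(p)e^{\pm i\psi}\big(1+O(e^{-2|\im\psi|})\big),$$
the sign being that for which $e^{\pm i\psi}$ is large.

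By (\ref{int}), the form $\alpha_{\tilde p}(\tilde\psi)$ is closed in $\tilde p$. So we may define
$$
S(\psi)=\int_0^p\alpha_{\tilde p}(\tilde\psi)=\Lambda(p)(x\cos\psi+y\sin\psi)+O(e^{-|\im\psi|}).
$$
This function is holomorphic outside the discs, and $S(\psi+\pi)=-S(\psi)$. Let $S_0$ be the displayed leading term. Apply Cauchy's theorem on $\mathbb C/\pi\mathbb Z$ to $(S-S_0)'/\sin(\theta_i-\psi)$. We get
\begin{equation}\label{res}
\sum_j\frac1{2\pi i}\oint_{\partial\Delta_j}\frac{S'(\psi)\,d\psi}{\sin(\theta_i-\psi)}=-S_0'(\theta_i)=\Lambda(x\sin\theta_i-y\cos\theta_i).
\end{equation}
Moreover,
$$S'=F_p'\,T,\qquad T(\psi)=\int_0^p\frac{\alpha_{\tilde p}'(\tilde\psi)}{F_{\tilde p}'(\tilde\psi)},$$
where the integrand is again closed. To obtain (\ref{H}), it suffices to find $h_j$, independent of $p$, such that
\begin{equation}\label{loop}
\frac1{2\pi i}\oint_{\partial\Delta_j}TQ\,d\psi=J_j(Q)\quad\mbox{for all }Q\mbox{ holomorphic on }\overline{\Delta}_j.
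\end{equation}

\smallskip
{\it Step 4: the functions $h_j$.} Fix $j$ and drop this index. Put $r=r_j(p)$ and $\rho=r_j(\tilde p)$, and let $t,\tilde t$ be the chosen coordinates at $p,\tilde p$. Separating odd and even parts, write
$$
\frac{\alpha'_{\tilde p}}{F'_{\tilde p}}=\frac{b(\tilde p,\tilde t^{\,2})}{\tilde t}+(\mbox{terms holomorphic in }\tilde t^{\,2}).
$$
Here $b$ is a 1-form on $M$, holomorphic in its second argument. By (\ref{char}), $b(\tilde p,0)$ is a non-zero multiple of $d\rho$. On $\partial\Delta$ we have
$$\tilde t=\sqrt{t^2-\delta_\rho},\qquad \delta_\rho=e(r-\rho).$$
So the terms holomorphic in $\tilde t^{\,2}$ do not contribute to (\ref{loop}).

We are free to choose the path defining $T$. Suppose first that $\theta_j$ is real. Fix a curve $\sigma(\rho)$ through the origin with $r_j(\sigma(\rho))=\rho$. Follow it from $\rho=c$ to $\rho=r$, and then go to $p$ along the level curve of $r_j$. On the level curve $\tilde t=t$, and $b(\tilde p,0)$ annihilates the tangent vector. So this part of $T$ is holomorphic in $\Delta$ and contributes nothing. If $\theta_j$ is not real, let $\sigma$ be the inverse of the coordinate $r_j$, and let $\rho$ run along the segment $[c,r]$.

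In both cases, shrink the contour onto the cut of $\tilde t$. The left side of (\ref{loop}) becomes
$$
\frac1\pi\int_c^rd\rho\int_{-\sqrt{\delta_\rho}}^{\sqrt{\delta_\rho}}b\big(\sigma(\rho),t^2-\delta_\rho\big)\Big(\frac{d\sigma}{d\rho}\Big)\frac{q(t)\,dt}{\sqrt{\delta_\rho-t^2}} .
$$
Put $f=r-et^2$, so that $\delta_\rho-t^2=e(f-\rho)$. Interchange the integrations; then $\rho$ runs from $c$ to $f$. The result is (\ref{J}) with
\begin{equation}\label{inv}
h(f)=\frac e\pi\int_0^1b\big(\sigma(\rho),e(\rho-f)\big)\Big(\frac{d\sigma}{d\rho}\Big)\bigg|_{\rho=c+s(f-c)}\frac{ds}{\sqrt{1-s}} .
\end{equation}
In the non-real case, $d\sigma/d\rho$ means $(f-c)^{-1}d\sigma/ds$. This function does not depend on $p$, and it has a non-zero limit at $f=c$. In the real case it is real and smooth.

It remains to show that $h$ is holomorphic in the non-real case. For fixed $f$, the two-valued form
$$b(\tilde p,e(\rho-f))\big/\sqrt{e(\rho-f)}$$
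is closed away from $\sigma(f)$, being half the difference of the closed forms $\alpha'/F'$ at the two roots of $F=f$. Up to a constant factor, $\sqrt{f-c}\,h(f)$ is its integral along a loop which starts at the origin and goes once round $\sigma(f)$. This loop can be kept fixed when $f$ varies slightly. Thus $h$ is holomorphic for $f\ne c$, and it is bounded, so it is holomorphic at $c$ too. Conjugate points give conjugate functions by (\ref{inv}). This proves the existence claim in (b).

\smallskip
{\it Step 5: uniqueness.} The germ determines $F^0$ and the active points. Suppose that two collections of functions $h_j$ give the same $r(x,y)$, and form $W$ from their difference. Then $W(\theta_k)=0$ along $r(x,y)$ for all $k$.

Differentiating $D_kF=0$ in $\theta$ gives $D_kF'=-\kappa_kF'/\sin^2(\theta-\theta_k)$. Together with (\ref{L}) this yields
$$
D_k\Big(\frac W{F'}\Big)=\frac{\kappa_kW(\theta_k)\cos(\theta-\theta_k)}{F'\sin^2(\theta-\theta_k)}=0
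$$
along $r(x,y)$. So $W/F'$, taken at a fixed value of $F$, does not depend on $(x,y)$. It vanishes at the origin, where $J=0$.

Hence the Cauchy integral $W$ vanishes on an open set of $\theta$, and so everywhere off the arcs. Its jumps across the arcs vanish as well. Thus the two functions $h_j$ agree on the segments $[c_j,r_j(x,y)]$, and these segments fill a neighbourhood of $c_j$.

Claim (c) follows from (\ref{H}) in one direction and from (\ref{inv}) in the other. \qed

\noindent{\bf Remark.} By Corollary \ref{webs}, the theorem also describes, near regular points, all geodesic $d$-webs with an Abelian relation. One takes $F^0$ of odd order $n\geq 3$ with $d$ zeros, all real and simple. The symbol $P_d/Q_{d-3}$ has at most $2d-3$ critical points, so these webs depend on at most $2d-3$ functions of one variable.

\section{Parametric form and examples}

For a generic polynomial integral all critical points are active, and they can be eliminated from (\ref{H}).

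\begin{corollary}\label{mom}
Let $F=2\Lambda^n\cos n\theta+\dots$ be a trigonometric polynomial with $N=n\ge2$. Then (\ref{H}) is equivalent to
\begin{equation}\label{moments}
J(e^{ik\psi})=0\quad(k=n-3,n-5,\dots,3-n),\qquad y+ix=-4n\Lambda^{n-1}J(e^{i(n-1)\psi}).
\end{equation}
\end{corollary}
\pf The functions $Q_i$ of Step 2 form a basis of the span of $e^{ik\psi}$, $k=n-1,n-3,\dots,1-n$. Moreover, $Q_i=4n\Lambda^n\cos((n-1)\psi+\theta_i)$ up to lower harmonics. So (\ref{H}) and (\ref{moments}) prescribe the same linear functional on this span. \qed

The surface is thus cut out by $n-2$ equations in the $n$-dimensional space of normalized polynomials, and one more integral gives its isothermal coordinate.

\medskip\noindent$\bullet$ {\it Liouville metrics.} For $n=2$ the critical points are $0$ and $\pi/2$, and $4\Lambda^2=r_1-r_2$. Equations (\ref{H}) say that $y$ is a function of $r_1$ and $x$ is a function of $r_2$. This is the classical answer.

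\medskip\noindent$\bullet$ {\it Finsterwalder's problem.} A cubic symbol with three distinct real roots has three real simple critical points. If all are active, the surface is
$$
J(1)=0,\qquad g=144\,\Lambda^2\,\big|d\big(\Lambda^2J(e^{2i\psi})\big)\big|^2,
$$
with three arbitrary real functions $h_j$, and the web is $F=0$. The remaining hexagonal geodesic 3-webs are given by (\ref{H}) with $N\le2$.

\medskip\noindent$\bullet$ {\it Algebraic metrics.} Step 2 uses only equation (\ref{L}), so other contours may be used as well. For odd $n\geq3$ take
$$J(Q)=\int_0^{2\pi}(F^2-2)\,Q\,d\psi .$$
Shifting the contour off the critical points, we get (\ref{L}) as in Step 1. At $F=2\cos n\psi$ all the moments in (\ref{moments}) vanish, and they are local coordinates on the space of normalized polynomials. So (\ref{moments}) defines an algebraic metric with an integral of degree $n$.

For $n=3$ write $F=2\re(\Lambda^3w^3+\bar\zeta w)$. Up to a constant factor, the metric is
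$$
g=\Lambda^2\,\big|d\big(\Lambda^2\zeta^2+2\Lambda^5\bar\zeta\,\big)\big|^2,\qquad\Lambda=(1-|\zeta|^2)^{1/6}.
$$
It carries a hexagonal geodesic 3-web near $\zeta=0$.

\section{Billiards with integrals of arbitrary degree}\label{billsec}

An integral of a billiard is an integral of the geodesic flow which is preserved by reflection at the boundary. So its symbol at each boundary point must be even in the angle to the tangent line. Cauchy integrals around the critical points will reduce this condition to an equation of Volterra type.

\begin{theorem}\label{bill}
For every $n\ge3$ there is a real-analytic family of Riemannian discs $(D_\varepsilon,g_\varepsilon)$, with real-analytic metrics and real-analytic strictly convex boundaries, such that $(D_0,g_0)$ is the Euclidean unit disc and the following holds for small $\varepsilon\ne0$. The billiard in $D_\varepsilon$ has a polynomial integral of degree $n$ which is not a function of the energy. Every polynomial integral of lower degree is a function of the energy.
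\end{theorem}
The proof occupies the rest of the section. Put
$$m=n-2,\qquad P(l)=l^m(1+l^2),\qquad a=\sqrt{m/n}=\sinh s_0 .$$
The non-zero critical points of $P$ are $\pm ia$.

\subsection{Metrics from holomorphic discs}

Take complex variables $(\Theta,\ell)$, with $\Theta$ defined modulo $2\pi$, and put $u=e^{i\Theta}$, $\xi=u\ell$. Consider
$$
\Phi=\ell^m\Big(1+\ell^2+\varepsilon\frac\ell u+\varepsilon u\ell^3\Big)=\ell^m\Big(1+\ell^2\big(1+\varepsilon(\xi+\xi^{-1})\big)\Big),\qquad\Omega=(1+\varphi(\xi))\,d\ell\wedge d\Theta .
$$
The function $\varphi$ is holomorphic for $|\xi|<2C$, where $C$ is a large constant. It has real Taylor coefficients and vanishes for $\varepsilon=0$. We also need a real number $\eta$, equal to $\log a-s_0$ for $\varepsilon=0$. Both depend analytically on $\varepsilon$ and will be chosen in Lemma \ref{volt}. Throughout, $\varepsilon$ is small compared with all other constants.

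Let $l$ lie outside two small discs around $\pm ia$, and let $C^{-1}<|u|(1+|l|)<C$. There the equation $\Phi=P(l)$ has a unique solution $\ell=l(1+O(\varepsilon))$. Indeed, after division by $l^m$ it is a small perturbation of an equation for $\ell/l$ whose derivative at $1$ is $m+nl^2$.

Write $\Omega=\varrho\,dl\wedge d\Theta$, and let $\varrho_0(l)$ be the constant term of the Laurent series of $\varrho$ in $u$. Define $\vartheta$ by requiring that $\partial_\Theta\vartheta=\varrho/\varrho_0$ and that $\vartheta-\Theta$ has no constant term in $u$. Then
$$\Phi=P(l),\qquad\Omega=\varrho_0(l)\,dl\wedge d\vartheta,\qquad\vartheta-\Theta=O(\varepsilon),\qquad\varrho_0=1+O(\varepsilon).$$
Near $l=\infty$, the functions $\ell/l$, $\varrho$ and $\vartheta-\Theta$ are holomorphic in $(1/l,ul)$. The involution $(\Theta,\ell)\mapsto(\Theta+\pi,-\ell)$ acts as $(\vartheta,l)\mapsto(\vartheta+\pi,-l)$. The function $\varrho_0$ is even, and real for real $l$. Hence $\Phi$ and $\Omega$ are real on the cylinder
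$$\mathcal G=\{l\in\mathbb R,\ \im\vartheta=\eta\}.$$

By a {\it disc} we mean a map $\theta\mapsto(\Theta,\ell)$ of the closed upper half-plane which sends the real axis to $\mathcal G$, and for which $\Theta-\theta$ and $w\ell$ are even holomorphic functions of $w$ for $|w|<1$. For $\varepsilon=0$ the discs are
\begin{equation}\label{flat}
\Theta=\theta+\gamma+i\eta,\qquad\ell=\re(\zeta e^{-i\theta})\ \ (\theta\in\mathbb R),\qquad\gamma\in\mathbb R,\ \zeta\in\mathbb C .
\end{equation}

\begin{lemma}\label{discs}
The discs close to (\ref{flat}) with $|\zeta|<2$, taken up to shifts of $\theta$, form a surface. It carries an analytic metric $g_\varepsilon$, depending analytically on $\varepsilon$, with $g_0=|dz|^2$ for $z=\zeta e^{i\gamma}$. The restriction $F$ of $\Phi$ to the discs is a polynomial integral of degree $n$ of its geodesic flow.
\end{lemma}
\pf The unknowns are the real functions $\re\vartheta-\theta$ and $l$ on the circle, in the Sobolev space $H^1$. The first is $\pi$-periodic and the second $\pi$-antiperiodic. We require that $\Theta-\theta$ and $w\ell$ have no negative Fourier modes, and that $\re(\Theta-\theta)=\gamma$ and $2w\ell=\zeta$ at $w=0$.

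For $\varepsilon=0$ these equations are affine with invertible linear part. The implicit function theorem gives a locally unique solution, analytic in $(\varepsilon,\zeta,\gamma)$. A shift of $\theta$ by $c$ replaces $(\zeta,\gamma)$ with $(\zeta e^{-ic},\gamma+c)$. So the solution is analytic in $\theta$ too. We set $\gamma=0$ and use $z=\zeta$ as the coordinate on the surface $M$.

Pull $\Omega$ back to $M\times S^1$. Its contraction with $\partial_\theta$ is
$$(1+\varphi(\xi))\,(\ell'\,d_M\Theta-\Theta'\,d_M\ell).$$
This form is real and $\pi$-antiperiodic, and has no Fourier modes below $-1$. So it equals $\alpha'$, where $\alpha=\cos\theta\,\omega_1+\sin\theta\,\omega_2$ for some real forms $\omega_1,\omega_2$ on $M$. The form $\Omega-d\alpha$ is closed and annihilated by $\partial_\theta$, so it does not depend on $\theta$. It is also antiperiodic. Hence $\Omega=d\alpha$.

Put $g_\varepsilon=\omega_1^2+\omega_2^2$. For $\varepsilon=0$ we find $\omega_1+i\omega_2=-i\,dz$, so this is a metric for small $\varepsilon$. The function $F$ is real, has parity $(-1)^n$, and has no modes below $-n$. So it is the restriction of a form of degree $n$ in momenta. Finally, $dF\wedge d\alpha=0$, because both factors are pulled back from the two-dimensional $\mathcal G$. \qed

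\subsection{The boundary}

For $U$ near $1$, let $k=k(U)$ be the root near $1$ of $k^m(1+Uk^2)=2$. Put
$$F^U(\theta)=(k\cos\theta)^m(1+Uk^2\cos^2\theta),\qquad U_q=1+2\varepsilon\cos q .$$

\begin{lemma}\label{volt}
One can choose $\varphi$ and $\eta$ so that for every real $q$ there is a disc on which $\Phi=F^{U_q}(\theta)$. It depends analytically on $(\varepsilon,q)$, is $2\pi$-periodic in $q$, and corresponds to $z=e^{iq}$ for $\varepsilon=0$.
\end{lemma}
\pf {\it Gluing.} The curve
\begin{equation}\label{model}
\xi=e^{iq},\qquad\ell=k(U_q)\cos\theta
\end{equation}
has the required values of $\Phi$, but is not a disc. We use it only on a small round neighbourhood $\Delta$ of $\pi/2+is_0$, where $\cos\theta$ is near $-ia$. The translate $\Delta+\pi$ is treated by the involution.

Outside these neighbourhoods, define $l=\cos\theta\,(1+O(\varepsilon))$ by $P(l)=F^{U_q}(\theta)$, and look for
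$$\vartheta=\theta+i\eta+A(w).$$
Here $A$ must be even, holomorphic also at $w=0$, and real for $|w|=1$.

Let $\vartheta_q$ be the value of $\vartheta$ on (\ref{model}) near $\partial\Delta$. There the two curves differ by the Hamiltonian flow of $\Phi$ during the time $(\vartheta-\vartheta_q)\varrho_0(l)/P'(l)$. If this time extends holomorphically to $\Delta$, we can apply the flow to (\ref{model}) over all of $\Delta$ and obtain the required disc. Put
$$
\nu=\frac{\varrho_0(l)\cos^{m-1}\theta}{P'(l)},\qquad\chi=\nu\,(\vartheta_q-\theta-i\eta).
$$
Outside the neighbourhoods, $\nu$ is even in $w$, holomorphic, and real for $|w|=1$. Its only zero is a double zero at $w=0$. So we need an even function $B=\nu A$ which is real for $|w|=1$, vanishes at $w=0$, and is such that $B-\chi$ extends holomorphically to $\Delta$. Take
$$
B=B_1(w)+\overline{B_1(1/\bar w)}-B_1(0),\qquad B_1(w)=-\frac1{2\pi i}\oint_{\partial\Delta}\frac{2\tilde w\,\chi(\tilde w)\,d\tilde w}{\tilde w^2-w^2}.
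$$
This function has all the required properties provided that $B_1(0)$ is real, that is,
\begin{equation}\label{cond}
\im\oint_{\partial\Delta}\chi\,d\theta=0 .
\end{equation}

\smallskip
{\it Computing the condition.} For $\theta\in\partial\Delta$, consider on the level $\Phi=F^{U_q}(\theta)$ the cycle $\xi=e^{i\tilde q}$, $q\le\tilde q\le q+2\pi$, which starts at the point (\ref{model}). Since $\vartheta-\Theta$ has no constant term, integration by parts gives
$$2\pi\vartheta_q=\int(\Theta-\pi)\,d\vartheta$$
along this cycle. Comparing the two expressions for $\Omega$, we get along it
$$
\frac{\varrho_0\,d\vartheta}{P'(l)}=\frac{(1+\varphi)\,d\tilde q}{\ell^{m-1}(m+nU_{\tilde q}\ell^2)}.
$$

Put $\theta=\pi/2+is$ and $\ell=-ip$. Then $p=p(s;U,V)$, with $U=U_q$ and $V=U_{\tilde q}$, is the root near $\sinh s$ of
$$p^m(1-Vp^2)=(k\sinh s)^m(1-Uk^2\sinh^2s).$$
Also $\Theta-\theta=\tilde q+i(\log p-s)$. Define
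$$
K(U,V)=\frac1{2\pi i}\oint\Big(\frac{\sinh s}p\Big)^{m-1}\frac{ds}{m-nVp^2},
$$
the contour being the circle about $s_0$ that corresponds to $\partial\Delta$. Define $K_1(U,V)$ by inserting the factor $\log p-s$ in this integral. Both functions are holomorphic near $(1,1)$ and real for real arguments. Taking residues at $s_0$, we find
$$K(1,1)=-\frac1{2n\sinh s_0\cosh s_0}\ne0,\qquad K_1(1,1)=(\log a-s_0)\,K(1,1).$$
Condition (\ref{cond}) becomes
$$
\int_q^{q+2\pi}\Big[(\tilde q-\pi)K\im\varphi+(K_1-\eta K)(1+\re\varphi)\Big]d\tilde q=0,
$$
where $K,K_1$ are taken at $(U_q,U_{\tilde q})$ and $\varphi$ at $e^{i\tilde q}$.

\smallskip
{\it Solving the condition.} Let $\mathcal B$ be the Banach space of bounded holomorphic functions on a small disc about $U=1$ that are real on the real axis. For $v\in\mathcal B$, let $\varphi$ be the part with positive powers of $\xi$ in the Laurent series of
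$$-2\varepsilon(\xi-\xi^{-1})\,v\big(1+\varepsilon(\xi+\xi^{-1})\big).$$
For small $\varepsilon$ it has the properties required above, and $\im\varphi(e^{iq})=v(U_q)\,dU_q/dq$. Integrating by parts, we see that (\ref{cond}) holds for all $q$ if, identically in $U$,
\begin{equation}\label{E}
\int_0^{2\pi}\Big[\int_{U_{\tilde q}}^UK(U,V)\,v(V)\,dV+(K_1-\eta K)(U,U_{\tilde q})\big(1+\re\varphi(e^{i\tilde q})\big)\Big]d\tilde q=0 .
\end{equation}

The value of the left side at $U=1$ and its $U$-derivative define an analytic map of $(\varepsilon,\eta,v)$ to $\mathbb R\times\mathcal B$. For $\varepsilon=0$ the equations are
$$
\eta K(1,1)=K_1(1,1),\qquad K(U,U)v(U)+\int_1^U\partial_UK(U,V)\,v(V)\,dV+\partial_U(K_1-\eta K)(U,1)=0 .
$$
The first gives $\eta=\log a-s_0$. The second is a Volterra equation of the second kind. So the system is affine with invertible linear part, and the implicit function theorem solves (\ref{E}) for small $\varepsilon$.

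For $\varepsilon=0$, the function $\chi-q\nu$ is holomorphic in $\Delta$, by the value of $\eta$. Hence $B=q\nu$ and $A=q$. The flow is then $\dot\Theta=P'(\ell)$, $\dot\ell=0$, and the glued curve is (\ref{flat}) with $\zeta=1$, $\gamma=q$. If $C$ is large, the curves and flow lines used above lie compactly in the domains of the coordinates involved. So the gluing remains defined for small $\varepsilon$. Replacing $q$ by $q+2\pi$ only adds $2\pi$ to $A$. \qed

By local uniqueness, these discs belong to the family of Lemma \ref{discs}. They form an analytic closed curve near the unit circle, which is therefore strictly convex. Let $D_\varepsilon$ be the domain it bounds.

Near the unit circle, $F$ has a non-degenerate maximum on each fibre. Its value $r$ equals $P(|z|)$ for $\varepsilon=0$, so $dr\neq0$. On $\partial D_\varepsilon$ we have $r=F^{U_q}(0)=2$. By (\ref{char}), the boundary is tangent to the direction of the maximum. Since $F^{U_q}$ is even, reflection preserves $F$.

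\subsection{The least degree}

Let $\varepsilon\ne0$. Measure $\theta$ from the tangent line to the boundary, and put $c=\cos\theta$. On the boundary,
$$F=b\,c^m+(2-b)\,c^{m+2},\qquad b=k(U_q)^m .$$
The function $b$ is analytic and not constant. Let $I$ be a homogeneous polynomial integral of the billiard. Take a boundary arc on which $b$ is a parameter. There $I$ is even in $\theta$, so $I=\sum_{j\le d}I_j(b)c^j$. If $I$ vanishes on the arc it is constant there, so we may assume $I_d\not\equiv0$.

For small $\theta\ge0$, use the coordinates $b$ and $Y=\sqrt{2-F}$. By strict convexity the billiard map is smooth up to $Y=0$, and has the form
$$(b,Y)\mapsto(b+Y\mu(b,Y),\,Y),\qquad\mu(b,0)\ne0 .$$
Suppose that some Taylor coefficient of $I$ in $Y$ depends on $b$, and let $j$ be the first such order. Then the invariance of $I$ fails in order $j+1$. So the Jacobian of $I$ and $F$ with respect to $(b,\theta)$ is flat at $\theta=0$. Being a trigonometric polynomial, it vanishes identically. This gives
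$$\big(mb+n(2-b)c^2\big)\,\partial_bI=c(1-c^2)\,\partial_cI ,$$
or, coefficient by coefficient,
$$mb\,\frac{dI_j}{db}-jI_j=-n(2-b)\frac{dI_{j-2}}{db}-(j-2)I_{j-2}.$$

By induction, every $I_j$ continues analytically to all $b>0$. The equation for $j=d+2$ gives $I_d={\rm const}\cdot(2-b)^{d/n}$. This is analytic at $b=2$ only if $n$ divides $d$. So if $\deg I<n$, then $d=0$ and $I$ is constant on the unit vectors along the arc.

Such arcs are dense in the boundary, and their complement is finite. Every geodesic reaches the boundary, because $g_\varepsilon$ is close to the Euclidean metric. Hence $I$ is constant on all unit vectors. Homogeneous components of an integral are integrals, so Theorem \ref{bill} is proved. \qed

\noindent{\bf Remark.} The last argument is local along the boundary. It shows that no boundary arc is a coordinate line of a Liouville net. So these polynomially integrable tables lie outside the Liouville picture proposed in \cite{GIT}.

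\section{Concluding remarks}

\noindent$\bullet$ {\it Singular points.} Like the Liouville normal form, Theorem \ref{main} describes an open dense set. It gives no normal forms where critical points collide, or where some $dr_j$ vanishes without $r_j$ being constant.

\medskip\noindent$\bullet$ {\it Other rational integrals.} Let a homogeneous rational integral have a constant finite value $c$ in an isotropic direction. Then $F-c$ or $(F-c)(F-\bar c)$ is a symbol, and Theorem \ref{main} applies. Integrals for which this value is not constant, such as generic fractional-linear ones \cite{AA}, are not covered.

\section{Appendix}

We verify (\ref{L}). Put $X=\theta-\theta_k$. If $u$ is $\Lambda\cos\theta$ or $\Lambda\sin\theta$, then
$$u(\theta)=u(\theta_k)\cos X+u'(\theta_k)\sin X,\qquad u'(\theta_k)=u'(\theta)\cos X+u(\theta)\sin X.$$
Hence $D_ku=-\kappa_k(u+u'\cot X)=-\kappa_ku'(\theta_k)/\sin X$, and this is the right side of (\ref{L}).

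For $u=1/\sin(\theta-\psi)$ put $Z=\psi-\theta_k$. From $D_kF=0$ we get $\partial_k\psi=-\kappa_k\cot Z$. So
$$
D_ku=\kappa_k\frac{\cos(X-Z)}{\sin^2(X-Z)}\,(\cot X-\cot Z)=-\frac{\kappa_k\cos(X-Z)}{\sin(X-Z)\sin X\sin Z}.
$$
The right side of (\ref{L}) equals
$$-\kappa_k\,\frac{\cos X\sin(X-Z)+\sin Z}{\sin^2X\,\sin Z\,\sin(X-Z)},$$
and its numerator is $\sin X\cos(X-Z)$. The two expressions agree.

\end{document}
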